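# LONG-RANGE ORDER FOR A TWO SPACE-DIMENSIONAL FLOCKING EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the anisotropic Burgers equation on the plane, driven by a non-conservative noise which is white in time and has finite range in space. We prove that its fluctuations stay bounded for all time, as predicted by Hwa and Kardar and by Toner. The equation therefore breaks a continuous symmetry in dimension two. The upper bounds have the predicted scaling exponents. We also construct the ordered stationary states and prove that a tracer is superdiffusive.

## 1. Introduction and Preliminaries

This paper concerns the large time behaviour of the equation

$$
\partial_t u+\lambda\,u\,\partial_y u=\Delta u+\dot W,\qquad u(0,\cdot)=0,\tag{1.1}
$$

where $t\ge 0$ and $z=(x,y)\in\mathbb R^2$. The noise is $W=\varrho*\mathcal W$, with $\mathcal W$ a cylindrical Wiener process on $L^2(\mathbb R^2)$. Its spatial covariance is $K=\varrho*\check\varrho$, where $\check\varrho(z)=\varrho(-z)$. Two conditions will be used:

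(C1) $\lambda>0$, and $\varrho\ne0$ is smooth with compact support.

(C2) $\int\varrho\ne0$, that is, the noise is not conservative.

For every $c\in\mathbb R$, the Galilean transformation

$$
u(t,x,y)\longmapsto c+u(t,x,y-\lambda ct)\tag{1.2}
$$

maps a solution to a solution driven by a noise with the same law. No mean value of $u$ is thus preferred. If $\lambda=0$ and (C2) holds, then $u(t,z)$ is Gaussian with variance equivalent to $(8\pi)^{-1}(\int\varrho)^2\ln t$, and there is no stationary state. This logarithmic divergence underlies the theorem of Mermin and Wagner (1966): in equilibrium, short-range planar systems do not break continuous symmetries.

Vicsek et al. (1995) and Toner and Tu (1995) argued that planar flocks escape this obstruction, because the orientation field transports itself. Equation (1.1) isolates that mechanism. It is the equation derived by Toner (2012) for a planar flock with births and deaths, written in the moving frame. There $x$ is the direction of flight and $u$ is, to first order, the angle of the velocity. The same equation had been introduced by Hwa and Kardar (1989) for a running sandpile. These authors predicted by renormalization arguments that any $\lambda\neq0$ makes the variance bounded. More precisely, fluctuations of lifetime $T$ should have

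$$
\text{amplitude } T^{-1/6},\qquad \text{extent } T^{1/2}\text{ in }x,\qquad \text{extent } T^{5/6}\text{ in }y.\tag{1.3}
$$

In Section 2 we prove the boundedness, for every $\lambda>0$ and every noise strength, together with upper bounds having the exponents (1.3). In Section 3 we construct a stationary solution for each mean value, and show that a tracer moves by at least order $T^{5/6}$.

We do not prove that the exponents are sharp: our lower bound on the amplitude is $T^{-1/4-\varepsilon}$. Nor do we treat fully rotation invariant flocks, whose exponents are debated (Chaté and Solon (2024)).

We know of no earlier proof that (1.1) has bounded fluctuations under (C2). Stationary solutions of Burgers equations in infinite volume were constructed for gradient forcing by Bakhtin, Cator and Khanin (2014), Dunlap, Graham and Ryzhik (2021) and Dunlap (2020). With conservative noise, the planar equation was studied by Cannizzaro, Gubinelli and Toninelli (2024) and by De Gaspari and Haunschmid-Sibitz (2024). For such noises the linear heat equation already has a stationary state. Debussche and Vovelle (2015) treat scalar conservation laws on a fixed torus.

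Our proof uses (1.2) twice. First, it shows that the conditional mean of $u$ given the distant past satisfies the one-sided inequality of Oleinik (1957). The idea of deriving such a bound from a symmetry and a comparison principle goes back to Bénilan and Crandall (1981). Second, it gives the total mass of the integrand in the Clark–Ocone formula as one plus a derivative, and the derivative has no effect on moments. For the role of Galilean invariance in one-dimensional fluctuation exponents, see Balázs, Quastel and Seppäläinen (2011).

We now fix the notation. We write $\|\cdot\|_k$ for the norm of $L^k(\Omega)$ and $(\mathcal F_t)$ for the filtration of $\mathcal W$. A random field is *homogeneous* if its law is invariant under spatial translations.

A *solution* on a time interval is a continuous random field satisfying the equation in the sense of distributions. It must be adapted to a filtration for which $\mathcal W$ is a Wiener process. Its moments of every order must be bounded uniformly in $z$ and locally uniformly in $t$. By interior parabolic regularity, $u-W$ is then $C^1$ in time and smooth in space. Lemma 4.2 shows that (1.1) has a unique solution $u$, which is homogeneous and centered.

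Let $u^L$ be the solution of (1.1) on the torus $(\mathbb R/L\mathbb Z)^2$, driven by the restriction of $\mathcal W$ to $[-L/2,L/2)^2$. On the torus, the equation for $u^L-W$ is solved path by path from any smooth initial condition (Ladyženskaja, Solonnikov and Ural'ceva (1968)). The maximum principle and parabolic estimates show that all spatial $C^n$ norms have finite moments. The solution depends differentiably on the initial condition and on the forcing. Lemma 4.2 gives $u^L\to u$.

For $a,b\ge0$, let $[f]_{a,b}$ be the average of $f$ over $[0,a]\times[0,b]$. The rectangle may degenerate to a segment or a point. Set

$$
\sigma=\|\varrho\|_{L^1}+\|\partial_y\varrho\|_{L^2},\qquad \kappa=(\sigma^2/\lambda)^{1/3},\qquad h_a(r)=\min(a^{-1},r^{-1/2}).
$$

The construction of $u$ is postponed to the Appendix. The letter $C$ denotes constants that may change from line to line. They are universal in Section 2, and may depend on $\lambda$ and $\varrho$ afterwards.

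## 2. Boundedness of the fluctuations

Our main result is the following.

**Theorem 2.1.** *Assume (C1). For all $t\ge0$, $z\in\mathbb R^2$ and $k\ge2$,*

$$
\|u(t,z)\|_k\le C(\sigma+\kappa)\sqrt k.\tag{2.1}
$$

*For $0<T\le t$ and $r>0$,*

$$
P\Big(\big|E(u(t,z)\mid\mathcal F_{t-T})\big|>r\,\kappa\,T^{-1/6}\Big)\le 2e^{-r^3/400}.\tag{2.2}
$$

*For $a,b\ge1$,*

$$
\big\|[u(t)]_{a,b}\big\|_k\le C(\sigma+\kappa)\sqrt k\,\min\big(b^{-1/5},\,a^{-1/3}(\ln 2a)^{2/3}\big).\tag{2.3}
$$

Since $\cos u\geq 1-u^2/2$, the magnetization $E\cos u(t,z)$ stays above $1/2$ for all time when $\sigma$ is small. For $\lambda=0$ it tends to zero under (C2), however weak the noise is.

The theorem will follow from an estimate on exponential moments. Fix $t>0$ and $\theta\in\mathbb R$, and define

$$
\Lambda_{a,b}(T)=\ln E\exp\Big(\theta\,E\big([u(t)]_{a,b}\mid\mathcal F_{(t-T)\vee0}\big)\Big),\qquad T\ge0.
$$

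This quantity is finite by Lemma 4.2, and it vanishes for $T\ge t$.

**Proposition 2.2.** *Assume (C1). For $a\ge0$ and $b,T>0$,*

$$
\Lambda_{a,0}(T)\le|\kappa\theta|^{3/2}\sum_{j\ge0}h_a(2^jT)^{1/2},\tag{2.4}
$$

$$
\Lambda_{a,b}(0)\le\Lambda_{a,0}(T)+\frac{\sigma^2\theta^2}{2b}\int_0^Th_a(r)\,dr.\tag{2.5}
$$

*Moreover, for $k\ge3$ and $y<y'$,*

$$
\big\|\big(u(t,x,y')-u(t,x,y)\big)_+\big\|_k\le\kappa\,k^{1/3}(y'-y).\tag{2.6}
$$

Let us first deduce the theorem.

*Proof of Theorem 2.1.* We have $h_a(r)\le r^{-1/2}$ and $\sum_j2^{-j/4}<7$. Hence (2.4) gives

$$
\Lambda_{a,0}(T)\le7\,|\kappa\,\theta\,T^{-1/6}|^{3/2}.\tag{2.7}
$$

Take $a=0$. Since $\sup_{v>0}(vr-7v^{3/2})=4r^3/1323$, the exponential Chebyshev inequality yields (2.2).

We shall use the following elementary fact. If $\ln Ee^{\theta X}\le(A\theta)^2+|B\theta|^{3/2}$ for all $\theta$, then $\|X\|_k\le C(A+B)\sqrt k$.

Apply (2.5) and (2.7) with $T=b^{6/5}$. For every $a\ge0$ we obtain

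$$
\Lambda_{a,b}(0)\le(\sigma\theta\, b^{-1/5})^2+7\,|\kappa\theta\, b^{-1/5}|^{3/2}.\tag{2.8}
$$

For $a,b\ge1$, the choice $T=1$ in (2.4) and (2.5) gives instead

$$
\Lambda_{a,b}(0)\le\frac{\sigma^2\theta^2}{2a}+C|\kappa\theta|^{3/2}a^{-1/2}\ln(2a).
$$

These two bounds prove (2.3).

Finally, write $v(y)=u(t,0,y)$. Then

$$
\int_0^1v\,dy-\int_0^1(v(y)-v(0))_+\,dy\;\le\; v(0)\;\le\;\int_{-1}^0v\,dy+\int_{-1}^0(v(0)-v(y))_+\,dy .
$$

So (2.1) follows from homogeneity, (2.6), and (2.8) with $a=0$, $b=1$. □

The next two lemmas take place on the torus. For a smooth deterministic function $f$, let $P_Tf(z)$ be the expectation at time $T$ and point $z$ of the solution started from $f$. The map $P_T$ is not linear. By the Markov property,

$$
E\big(u^L(t)\mid\mathcal F_s\big)=P_{t-s}\,u^L(s).
$$

Let $\varphi$ be a smooth probability density on the torus. Given a solution $v$ on $[s,t]$, let $(\psi_r)_{s\le r\le t}$ solve, path by path, the backward equation

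$$
\partial_r\psi+\Delta\psi+\lambda v\,\partial_y\psi=0,\qquad\psi_t=\varphi.\tag{2.9}
$$

The maximum principle gives $0\le\psi\le\sup\varphi$. This equation is adjoint to the linearization of (1.1) around $v$. Thus, if $\partial_rw+\lambda\partial_y(vw)=\Delta w+q$, then

$$
\int\varphi\,w(t)=\int\psi_s\,w(s)+\int_s^t\!\!\int\psi_r\,q(r)\,dr.\tag{2.10}
$$

**Lemma 2.3.** *Let $v$ be the solution started from $f$ at time $s$, and set $T=t-s>0$. Then*

$$
E\int\psi_s=1-\lambda T\int\varphi\;\partial_yP_Tf.\tag{2.11}
$$

*Consequently,*

$$
\partial_yP_Tf\le\frac1{\lambda T}.\tag{2.12}
$$

*Proof.* Let $v^c$ be the solution started from $f+c$. The field

$$
v^c\big(r,x,y+\lambda c(r-s)\big)-c
$$

starts from $f$. It solves the same equation, with the noise at time $r$ translated by $\lambda c(r-s)$. This noise has the law of the original one, because the latter is white in time and homogeneous. By uniqueness,

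$$
P_T(f+c)(x,y)=c+P_Tf(x,y-\lambda cT).
$$

Integrate against $\varphi$ and differentiate at $c=0$. By (2.10) and the bound on $\psi$, the left-hand side has derivative $E\int\psi_s$. This proves (2.11). The left-hand side of (2.11) is nonnegative for every $\varphi$, whence (2.12). □

**Lemma 2.4.** *Let $a\ge0$, $b>0$ and $L\ge2\sqrt t$. Let $\varphi(x,y)=\alpha(x)\beta(y)$, where $\alpha$ and $\beta$ are smooth probability densities on the circle with $\alpha\le1/a$ and $\beta\le1/b$. Set*

$$
M_s=E\Big(\int\varphi\,u^L(t)\,\Big|\,\mathcal F_s\Big).
$$

*Then, for $0\le s_0\le s_1\le t$,*

$$
Ee^{\theta M_{s_1}}\le Ee^{\theta M_{s_0}}\,\exp\Big(\frac{\sigma^2\theta^2}{2b}\int_{s_0}^{s_1}h_a(t-s)\,ds\Big).\tag{2.13}
$$

*Proof.* Define $\psi$ by (2.9) with $v=u^L$. By (2.10), the Malliavin derivative of $\int\varphi\,u^L(t)$ at time $s$ is $\check\varrho*\psi_s$, which is bounded. Put $\bar\psi_s=E(\psi_s\mid\mathcal F_s)$. The Clark–Ocone formula (Nualart (2006), Proposition 1.3.14) shows that $M$ is a continuous martingale with

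$$
\frac d{ds}\langle M\rangle_s=\|\check\varrho*\bar\psi_s\|_{L^2}^2\le\sigma^2\,\sup\bar\psi_s\,\int\bar\psi_s.\tag{2.14}
$$

We estimate the last two factors separately.

Let $g_r$ be the kernel of $e^{r\partial_x^2}$ on the circle. For $r\le t$,

$$
g_r\le(4\pi r)^{-1/2}+L^{-1}\le r^{-1/2}.
$$

The function $b^{-1}(g_{t-s}*\alpha)(x)$ does not depend on $y$, so it solves the differential equation in (2.9), whatever $v$ is. It dominates $\varphi$ at $s=t$. By the maximum principle,

$$
\sup\bar\psi_s\le b^{-1}h_a(t-s).\tag{2.15}
$$

Next, let $M_s(z)$ be defined like $M_s$, with $u^L(t)$ replaced by $u^L(t,z+\cdot)$. This is a smooth homogeneous field. The Markov property and (2.11) give

$$
\int\bar\psi_s=1-\lambda(t-s)\,\partial_yM_s(0).\tag{2.16}
$$

Let $\eta$ be convex and of class $C^2$, with $\eta''$ bounded. By homogeneity,

$$
E\big(\eta''(M_s(z))\,\partial_yM_s(z)\big)=\partial_y\,E\,\eta'(M_s(z))=0 .
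$$

The second term in (2.16) therefore disappears after multiplying by $\eta''(M_s)$ and taking expectations. Since $\eta''\geq 0$, Itô's formula and (2.14)–(2.16) yield

$$
\frac d{ds}E\,\eta(M_s)\le\frac{\sigma^2}{2b}\,h_a(t-s)\,E\,\eta''(M_s).
$$

Choose $\eta(m)=e^{\theta m}$ for $\theta m\le R$, continued beyond this point by its second order Taylor polynomial. Then $\eta''\le\theta^2\eta$, and $\eta(m)$ increases to $e^{\theta m}$ as $R\to\infty$. Gronwall's lemma and monotone convergence give (2.13). □

*Proof of Proposition 2.2.* Define $\Lambda^L$ like $\Lambda$, with $u^L$ in place of $u$. By Lemma 4.2, $\Lambda^L_{a,b}(T)\to\Lambda_{a,b}(T)$ as $L\to\infty$.

Apply Lemma 2.4 to mollifications of the uniform measure on the rectangle. Remove the mollification, then let $L\to\infty$. For $0\le T\le T'$ this gives

$$
\Lambda_{a,b}(T)\le\Lambda_{a,b}(T')+\frac{\sigma^2\theta^2}{2b}\int_T^{T'}h_a(r)\,dr.\tag{2.17}
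$$

Jensen's inequality and homogeneity give

$$
\Lambda_{a,b}(T)\le\Lambda_{a,0}(T).\tag{2.18}
$$

Together these prove (2.5).

We need a converse to (2.18). Let $0<T\le t$ and $\bar u=E(u^L(t)\mid\mathcal F_{t-T})$. By (2.12),

$$
\frac1b\int_0^b\bar u(x,y)\,dy-\frac b{2\lambda T}\le\bar u(x,0)\le\frac1b\int_{-b}^0\bar u(x,y)\,dy+\frac b{2\lambda T}.
$$

Average over $x\in[0,a]$. Use the upper bound if $\theta>0$ and the lower bound if $\theta<0$. By homogeneity, and after letting $L\to\infty$,

$$
\Lambda_{a,0}(T)\le\Lambda_{a,b}(T)+\frac{|\theta|\,b}{2\lambda T}.\tag{2.19}
$$

This holds trivially for $T>t$. Now apply (2.19), then (2.17) with $T'=2T$, then (2.18):

$$
\Lambda_{a,0}(T)\le\Lambda_{a,0}(2T)+\frac{|\theta|\,b}{2\lambda T}+\frac{\sigma^2\theta^2\,T\,h_a(T)}{2b}.
$$

The length $b$ is arbitrary. Minimizing over it, we obtain

$$
\Lambda_{a,0}(T)\le\Lambda_{a,0}(2T)+|\kappa\theta|^{3/2}h_a(T)^{1/2}.
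$$

Iterating until $2^jT\ge t$ proves (2.4).

It remains to prove (2.6). The derivative $p=\partial_yu^L$ satisfies

$$
\partial_tp+\lambda\,\partial_y(u^Lp)=\Delta p+\partial_y\dot W.
$$

For $\eta(p)=p_+^k$, homogeneity allows us to integrate by parts:

$$
E\big(\eta'(p)\,\partial_y(u^Lp)\big)=E\big(p^2\eta'(p)-p\,\eta(p)\big)=(k-1)\,Ep_+^{k+1}.
$$

Likewise $E(\eta'(p)\Delta p)\le0$. Set $m(t)=Ep_+^k$. Itô's formula and Hölder's inequality give

$$
m'\le-\lambda(k-1)Ep_+^{k+1}+\tfrac12k(k-1)\sigma^2Ep_+^{k-2}\le(k-1)\,m^{1-2/k}\big(\tfrac12k\sigma^2-\lambda m^{3/k}\big).
$$

Since $m(0)=0$, it follows that $\|p_+\|_k\le\kappa k^{1/3}$ at all times. Integrating from $y$ to $y'$ and letting $L\to\infty$ gives (2.6). □

**Remark 2.5.** If $x$ ranges over $\mathbb R^{d-1}$ with $d\geq 2$, the same proof applies with $h_0(r)=r^{-(d-1)/2}$. It gives (2.2) with $T^{-(d-1)/6}$ in place of $T^{-1/6}$. For $d=3$ this is again the exponent predicted by Hwa and Kardar (1989).

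## 3. Ordered states and lower bounds

We now extend the noise to negative times. A solution on $\mathbb R$ is called *stationary* if its joint law with the increments of the noise is invariant under translations of space and time.

**Theorem 3.1.** *Assume (C1) and let $c\in\mathbb R$.*

*(i) As $s\to-\infty$, the solution started from the constant $c$ at time $s$ converges at each point, in every $L^k(\Omega)$, to a stationary solution $U^c$. The field $U^c$ is mixing in space and time, and $U^c-c$ satisfies (2.1) and (2.3).*

*(ii) If $V$ is a stationary solution and $[V(0)]_{n,n}\to c$ in probability, then $V=U^c$.*

*(iii) Under (C2), the spatial covariance of $U^c$ is not integrable.*

The transformations (1.2) permute the laws of the fields $U^c$ and fix none of them. In this sense the symmetry is broken.

The proof relies on the next lemma. It adapts the ordering argument used on the line by Dunlap, Graham and Ryzhik (2021).

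**Lemma 3.2.** *Let $V$ be a stationary solution with $[V(0)]_{n,n}\to0$ in probability. Let $u$ solve (1.1) with the same noise. Then $E|u(t,0)-V(t,0)|\to0$ as $t\to\infty$.*

*Proof.* The pair $(u,V)$ is homogeneous. Taking expectations in Kato's inequality (4.2) shows that $E|u(t,0)-V(t,0)|$ is nonincreasing. Let $D$ be its limit.

Shift $u$, $V$ and the noise by an independent time, uniform on $[0,N]$. By (2.1) and Lemma 4.1, the resulting laws are tight for locally uniform convergence of the fields. A limit point as $N\to\infty$ is a jointly stationary pair of solutions with a common noise. Their difference $w$ satisfies $E|w|=D$. By (2.3) and the assumption on $V$, it also satisfies

$$
\lim_{n\to\infty}E\,\big|[w(0)]_{n,n}\big|=0.\tag{3.1}
$$

For this pair, the left-hand side of (4.2) is a nonpositive measure. Its expectation is zero by stationarity, so it vanishes. Hence $w_+$ and $w_-$ are both nonnegative weak solutions of the linear equation (4.1), whose coefficients are locally bounded.

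By the parabolic Harnack inequality (Aronson and Serrin (1967)), such a solution which is positive at one point is positive everywhere at all later times. But $w_+w_-=0$, so $w(0)$ cannot take both signs. Therefore

$$
E\,\big|[w(0)]_{n,n}\big|=E\,[\,|w(0)|\,]_{n,n}=D
$$

for every $n$, and (3.1) gives $D=0$. □

*Proof of Theorem 3.1.* By (1.2) we may take $c=0$. Applying the same time averaging to $u$ alone produces, on some probability space, a stationary solution which satisfies (2.1) and (2.3).

Let $V$ be any stationary solution as in (ii), and let $u^s$ start from zero at time $s$. Lemma 3.2 and stationarity give $u^s(t,z)\to V(t,z)$ in $L^1(\Omega)$ as $s\to-\infty$. By (2.1), the convergence holds in every $L^k(\Omega)$.

Since one such $V$ exists, $u^s$ converges. Its limit $U=U^0$ equals every such $V$. This limit is a function of the white noise which commutes with translations, so it is mixing. This proves (i) and (ii).

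For (iii), fix a nonzero $\chi_0\in C_c^\infty(\mathbb R^2)$. Set $\chi(x,y)=\chi_0(x/a,y/a^2)$ and $X=\int\chi\,U$. Itô's formula for $X^2$ and stationarity give

$$
\|\check\varrho*\chi\|_{L^2}^2=-2E\Big(X\int U\Delta\chi\Big)-\lambda E\Big(X\int U^2\,\partial_y\chi\Big).
$$

By (C2), the left-hand side is at least $a^3/C$ for large $a$.

Suppose the covariance is integrable. Then $\|\int fU\|_2\le C\|f\|_{L^2}$ for every test function $f$, so the first term on the right is $O(a)$. The second is at most

$$
C\|\chi\|_{L^2}\|\partial_y\chi\|_{L^1}=O(a^{5/2}).
$$

This is a contradiction for large $a$. □

We turn to transport. Let $B$ be a planar Brownian motion independent of the noise. Let $Z_{s,t}=(X_{s,t},Y_{s,t})$ be the position at time $t$ of the tracer

$$
dZ_r=\big(0,\lambda u(r,Z_r)\big)\,dr+\sqrt2\,dB_r,\qquad Z_s=0.
$$

It does not explode, by Lemma 4.1. Its law describes how a small perturbation of $u$ spreads.

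**Proposition 3.3.** *Assume (C1) and (C2), and let $\varepsilon>0$. For all large $t$,*

$$
\frac2t\int_0^{t/2}E|Y_{s,t}|\,ds\ge C^{-1}t^{5/6},\tag{3.2}
$$

$$
C^{-1}t^{-1/4-\varepsilon}\le\big\|E(u(t,0)\mid\mathcal F_{t/2})\big\|_2\le C\,t^{-1/6}.\tag{3.3}
$$

*Proof.* Denote the norm in (3.3) by $A(t)$. Its upper bound follows from (2.2).

For $\chi\in C_c^\infty(\mathbb R^2)$, set $N=\int\chi\,W(t/2)$. We claim that

$$
E\big(u(t,0)\,N\big)=\int_0^{t/2}E\,(K*\chi)(-Z_{s,t})\,ds.\tag{3.4}
$$

On the torus, Gaussian integration by parts gives

$$
E\Big(N\int\varphi\,u^L(t)\Big)=\int_0^{t/2}\!\!\int(E\psi_s)\,(K*\chi)\,ds.
$$

Equation (2.9) is the backward equation of the tracer $Z^L$ carried by $u^L$. By homogeneity, $E\psi_s(z)=E\varphi(z+Z^L_{s,t})$. Let $\varphi$ tend to the Dirac mass at the origin, then let $L\to\infty$. The drifts converge locally uniformly in probability, so the tracers converge in law. This proves (3.4).

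Choose $\chi(x,y)=\chi_0(x/(3\sqrt t),\,y/b)$, where $0\le\chi_0\le1$, $\chi_0=1$ on $[-1,1]^2$, and $b=b(t)\to\infty$. Then $K*\chi=(\int\varrho)^2\chi+o(1)$ uniformly.

The variable $N$ is $\mathcal F_{t/2}$-measurable, so the left-hand side of (3.4) is at most

$$
A(t)\|N\|_2\le CA(t)\,t^{3/4}b^{1/2}.
$$

Also $P(|X_{s,t}|>3\sqrt t)\le2/9$. Therefore

$$
\frac2t\int_0^{t/2}P(|Y_{s,t}|\le b)\,ds\le\frac29+o(1)+C\,A(t)\,t^{-1/4}b^{1/2}.\tag{3.5}
$$

Take $b=\delta t^{5/6}$ with $\delta$ small. The right-hand side is then below $1/2$ for large $t$, which gives (3.2).

Next assume $\varepsilon<1/2$, as we may, and take $b=t^{1+2\varepsilon}$. By (2.1) and Lemma 4.1, with probability tending to one,

$$
|u(r,z)|\le t^\varepsilon\qquad\text{for all } r\le t,\ |z|\le t^2.
$$

The left-hand side of (3.5) then tends to one. This gives the lower bound in (3.3). □

## 4. Appendix

Here we construct the solution on the plane. None of the arguments depends on Sections 2 and 3.

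If $v$ and $v'$ are solutions with the same noise, their difference $w=v-v'$ is a classical solution of

$$
\partial_tw+\partial_y(\gamma w)=\Delta w,\qquad\gamma=\tfrac\lambda2(v+v').\tag{4.1}
$$

Approximating $|w|$ by $(w^2+\delta)^{1/2}$ gives Kato's inequality, in the sense of distributions:

$$
\partial_t|w|+\partial_y(\gamma|w|)-\Delta|w|\le0.\tag{4.2}
$$

We write $\langle z\rangle=(1+|z|^2)^{1/2}$.

**Lemma 4.1.** *Let $v$ be a solution on $[s,s+2]$ with $\|v(t,z)\|_{2k}\le M$ for all $t,z$, where $k\ge2$. Then, for $t,t'\in[s+1,s+2]$,*

$$
\|v(t,z)-v(t',z')\|_k\le C_{k,M}\big(|t-t'|^{1/4}+|z-z'|^{1/2}\big).
$$

*For $k$ large, the supremum of $|v|$ over any unit cube of $[s+1,s+2]\times\mathbb R^2$ is bounded in $L^k(\Omega)$ by $C_{k,M}$. So is the supremum of $\langle z\rangle^{-1/2}|v|$ over this whole set.*

*If $v(s)=0$, the conclusions hold on all of $[s,s+2]$. They also hold for $u^L$, uniformly in large $L$.*

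*Proof.* Let $G$ be the planar heat kernel. The moment bound justifies Duhamel's formula

$$
v(t)=G_{t-s}*v(s)-\frac\lambda2\int_s^t\partial_yG_{t-r}*v(r)^2\,dr+\int_s^tG_{t-r}*dW(r).
$$

The first term has bounded derivatives in $L^k(\Omega)$ for $t\ge s+1$. The last term is Gaussian, and its increments are of order $|t-t'|^{1/2}+|z-z'|$.

For the middle term, use Minkowski's inequality with $\|\partial_yG_r\|_{L^1}\le Cr^{-1/2}$ and

$$
\|\partial_yG_{r+\tau}(\cdot+\zeta)-\partial_yG_r\|_{L^1}\le C\,r^{-3/4}\big(\tau^{1/4}+|\zeta|^{1/2}\big).
$$

This proves the bound on the increments. The bounds on the suprema follow from Kolmogorov's criterion and a sum over unit cubes. □

**Lemma 4.2.** *Assume (C1). Equation (1.1) has a unique solution $u$. It is a function of the noise which commutes with spatial translations, and it is centered. As $L\to\infty$, $u^L\to u$ locally uniformly in probability, and at each point in every $L^k(\Omega)$. For fixed $t$ and $\theta$, the moments $Ee^{\theta u^L(t,z)}$ are bounded uniformly in $z$ and in large $L$.*

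*Proof.* Apply Itô's formula to $(u^L)^{2n}$ and take expectations. By homogeneity the transport term vanishes and the Laplacian term is nonpositive. Hence

$$
\frac d{dt}E(u^L)^{2n}\le n(2n-1)\,\|\varrho\|_{L^2}^2\,E(u^L)^{2n-2}.
$$

By induction, the even moments of $u^L(t,z)$ are at most those of a centered Gaussian variable with variance $t\|\varrho\|_{L^2}^2$. This gives the exponential moments and makes Lemma 4.1 applicable.

Fix a bounded time interval, and let $L'\ge L$ be large. The two noises agree on the disc $|z|\le L/3$, so $w=u^L-u^{L'}$ satisfies (4.2) there. Set

$$
\Gamma=1+\sup_{t,z}\,\langle z\rangle^{-1/2}\big(|u^L|+|u^{L'}|\big),\qquad\phi(z)=e^{-\langle z\rangle^{1/2}}.
$$

The variables $\Gamma$ are tight by Lemma 4.1, and $|\gamma||\nabla\phi|+|\Delta\phi|\le C\Gamma\phi$.

Let $\chi$ be a smooth cutoff supported in that disc and equal to one for $|z|\le L/4$. Testing (4.2) against $\phi\chi$ gives

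$$
\frac d{dt}\int|w|\,\phi\chi\le C\,\Gamma\int|w|\,\phi\chi+C\,\Gamma^2e^{-\sqrt L/4}.
$$

By Gronwall's lemma, $(u^L)$ is Cauchy in probability in $L^1_{\rm loc}$. Lemma 4.1 and the moment bounds upgrade this to the stated convergence, and the limit solves (1.1).

The same computation for two solutions on the plane proves pathwise uniqueness. Uniqueness implies that $u$ commutes with translations. Finally, $u^L$ is homogeneous and its spatial mean is a centered Brownian motion. So $u^L$, and hence $u$, is centered. □
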